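\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\title{Cantor Sets and Their Centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conc}{\operatorname{conc}}

\begin{document}

\begin{abstract}
A set containing a sphere around every point has positive measure, while a set containing the skeleton of a cube around every point can be null. We take up the same question for self-similar Cantor sets. We prove an analogue of the Stein--Bourgain maximal theorem for every self-similar measure on the line whose Fourier transform has some power decay. The maximal operator is bounded on $L^p$ for large $p$, and for all $p>1+1/s$ if the measure is Ahlfors $s$-regular. Consequently, for all contraction ratios outside a set of Hausdorff dimension zero, a set containing a scaled central Cantor set (or Cantor dust in $\R^n$) around every point has positive measure. The decay hypothesis cannot be dropped: for almost every translate of the middle-third Cantor measure, the maximal operator is unbounded on $L^p$ for all finite $p$.
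\end{abstract}

\maketitle

\section{Introduction and Statements of Results}

\subsection{Introduction}

Fix a compact set $T\subseteq\R^n$, and say that $B$ contains a \emph{copy of $T$ around $x$} if $x+rT\subseteq B$ for some $r>0$. How small can $B$ be if this happens for many centers $x$? Thornton \cite{Th}, following Keleti, Nagy, and Shmerkin \cite{KNS}, studied this for skeleta of cubes. The question comes from the theorems of Stein, Bourgain, and Marstrand on spheres, and the underlying problem is to decide which patterns behave like the sphere and which like the cube; see the survey \cite{Ke}. When every point is a center, the following is known.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c}
Pattern $T$ & The set $B$ \\ \hline
skeleton of a cube & can have $\dim_H B=n-1$ \cite{KNS,Th,CCHK}\\
certain Cantor sets of dimension $s$ & can have $\dim_H B=\frac{1+s}{2}$ (M\'ath\'e, see \cite{Ke})\\
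Ahlfors regular Cantor set in $\R$ & has $\dim_H B=1$ (by \cite[Theorem 1.1]{CSWZ})\\
certain random Cantor sets & has positive measure \cite{LP,SS}\\
sphere & has positive measure \cite{St,Bo,Ma}
\end{tabular}
\end{center}

We want to know whether the last two rows extend to self-similar sets. The basic example is the Cantor dust, obtained by replacing each vertex of a cube with the vertices of a smaller cube, and so on forever. There is no curvature or randomness to exploit here, and on the line a singular measure never has the Fourier decay required by the theorem of Rubio de Francia \cite{RdF}.

The question for self-similar sets is raised in \cite{Ke,Ho}. The $L^p$ maximal theorems of \L aba and Pramanik \cite{LP} and of Shmerkin and Suomala \cite{SS} concern sets of dimension greater than $2/3$ and $1/2$, respectively, which are randomized at every scale. \L aba \cite{La} treated self-similar sets with specially chosen digits, but with a loss of derivatives, which rules out conclusions about positive measure. Differentiation along a lacunary sequence of dilations was proved recently in \cite{BIK}. As far as we know, no $L^p$ bound for all dilations was available for any self-similar Cantor set of dimension less than $1$. We prove such bounds for nearly all contraction ratios, and show that some ratios really are exceptional.

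\subsection{Notation}

Unless we say otherwise, a \emph{measure} is a compactly supported Borel probability measure on $\R$. We write
\[A^\nu_rf(x)=\int f(x+rt)\,d\nu(t),\qquad M_\nu f=\sup_{r>0}A^\nu_r|f|,\qquad \hat\nu(\xi)=\int e^{i\xi t}\,d\nu(t).\]
We say $\nu$ has \emph{power decay} if $|\hat\nu(\xi)|\le O(|\xi|^{-\alpha})$ for some $\alpha>0$. For $0<s\le1$, it is \emph{$s$-regular} if $\nu([t-h,t+h])$ is comparable to $h^s$ for all $t\in\supp\nu$ and $0<h\le 1$. It is \emph{self-similar} if $\nu=\sum_i p_i\,g_i\nu$ for finitely many weights $p_i>0$ and maps $g_i(t)=\rho_it+t_i$, with $0<|\rho_i|<1$, having no common fixed point. No separation condition is assumed.

For $0<\rho<1/2$, let $\nu_\rho$ be the law of $\sum_{k\ge1}\pm\rho^k$, where signs are always independent and fair. It is self-similar and $s$-regular with $s=\log 2/\log(1/\rho)$. Its support is the central Cantor set $C_\rho$, and $C_\rho^n$ is the Cantor dust.

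The \emph{spectrum} of a function is the support of its Fourier transform. The size of a finite set $A$ is $|A|$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on the measure, on exponents, and on $\varepsilon$, but never on the scale $\delta$, the frequency $\lambda$, or the sets and functions being estimated.

\subsection{Main Results}

\begin{thm}\label{int:main}
Let $\nu$ be a self-similar measure with power decay. Then
\begin{enumerate}
\item $M_\nu$ is bounded on $L^p(\R)$ for all sufficiently large $p$, and
\item if $\nu$ is $s$-regular, $M_\nu$ is bounded on $L^p(\R)$ for all $p>1+\frac1s$.
\end{enumerate}
The same holds for any measure $\nu$ with power decay which is the convolution of a self-similar measure with another measure.
\end{thm}

The rate of decay and the dimension can be arbitrarily small. In (2), the condition $p\ge 1/s$ is necessary \cite[Lemma 1.2]{SS}.

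\begin{cor}\label{int:centers}
Let $\nu$ and $p<\infty$ be as in Theorem \ref{int:main}.
\begin{enumerate}
\item For every Borel $f\in L^p(\R)$, $A^\nu_rf\to f$ almost everywhere as $r\to0^+$.
\item There is $d<1$ such that, if $\dim_HS>d$ and $B$ contains a copy of $\supp\nu$ around every point of $S$, then $B$ is not Lebesgue null.
\end{enumerate}
\end{cor}

\begin{cor}\label{int:dust}
There is a set $E\subseteq(0,1/2)$ of Hausdorff dimension $0$ such that the following holds for all $\rho\in(0,1/2)\setminus E$, all $n\ge1$, and all $a\in\R^n$. If $S\subseteq\R^n$ is not null and $B$ contains a copy of $a+C_\rho^n$ around every point of $S$, then $B$ is not null.
\end{cor}

The decay hypothesis and the exceptional set are both needed:

\begin{thm}\label{int:null}
Let $m\ge3$ be an integer. For almost every $a\in\R$ there is a null $G_\delta$ set $B\subseteq\R$ such that, for every $x\in\R$, there are arbitrarily small $r>0$ with
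\[x+r(a+t)\in B\quad\text{for $\nu_{1/m}$-almost every }t.\]
If $m\ge4$, this can be arranged for every $t\in C_{1/m}$.
\end{thm}

In particular, almost every translate of the middle-third Cantor measure has a maximal operator which is unbounded on $L^p$ for every $p<\infty$.

The range of exponents in Theorem \ref{int:main} comes from a discrete estimate that needs neither decay nor self-similarity. Put $T_\delta=\{t\in\delta\Z:[t,t+\delta)\cap\supp\nu\ne\emptyset\}$.

\begin{thm}\label{int:disc}
Let $\nu$ be $s$-regular and $\varepsilon>0$. There is an integer $K\ge2$ such that the following holds for all $\delta=K^{-n}$, $n\ge1$, and $0<\theta\le1$. Let $B,S\subseteq\delta\Z$ be finite. Suppose that for each $x\in S$ there is $r\in\delta\Z\cap[1,2)$ such that $x+\delta\lfloor rt/\delta\rfloor\in B$ for at least $\theta\delta^{-s}$ points $t\in T_\delta$. Then
\[|B|\ge\Omega\left(\delta^\varepsilon\,\theta^{1+1/s}\,|S|\right).\]
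\end{thm}

This is a Furstenberg-type estimate, closely related to the work of Orponen and Shmerkin \cite{OS} and of Cohen, Shmerkin, Wang, and Zakharov \cite{CSWZ}, who showed that uniformly perfect sets of directions suffice for Marstrand's projection theorem. We give a short direct proof of the form we need. A bound losing $\delta^\varepsilon$ cannot give positive measure, however. The main point of the paper is the gain of a power of the frequency in Theorem \ref{smoothing}.

\subsection{Structure of the Paper}
Section \ref{sec:disc} contains the discrete estimate, and Section \ref{sec:primer} recalls some background. Section \ref{sec:smooth} proves the local smoothing estimate, independently of Section \ref{sec:disc}. Theorem \ref{int:main} and its corollaries are deduced in Section \ref{sec:max}. The null sets are built in Section \ref{sec:null}, and Section \ref{sec:open} describes what remains open.

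\section{Discrete Results}\label{sec:disc}

In this section $K$ is a large integer, and $\log$, entropy $H$, and mutual information $I$ are taken to base $K$. For $w\in\R$ and $j\in\Z$, write $w_j=K^{-j}\lfloor K^jw\rfloor$. We write $o(1)$ for a quantity which tends to $0$ as $K\to\infty$, at a rate depending only on $\nu$, provided $n$ is large in terms of $K$. For example, a variable with $O(1)$ values has entropy $o(1)$.

The key lemma says that randomness in the radius and randomness in the pattern together force the image to be uniform. It is a finitary version of the commutator argument in the high entropy method of Einsiedler and Katok \cite{EK}. We combine it with a scale-by-scale entropy count in the style of Hochman \cite{Ho2}.

Say that $U$ and $V$ are \emph{$\gamma$-independent given $\Gamma$} if the law of $(\Gamma,U,V)$ is within total variation distance $\gamma$ of a law under which $U$ and $V$ are conditionally independent given $\Gamma$. Recall that if two joint laws are within $\gamma$, then their conditional laws are within $2\gamma$ on average. For a real variable $U$, put
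\[\conc(U\mid\Gamma)=\sup_w\ \Pp\left(|U-w(\Gamma)|<1/K\right),\]
where $w$ ranges over measurable functions.

\begin{lem}[Commutator Lemma]\label{comm}
Let $\Gamma$ be a random variable, and let $Y,Y',R,Z$ be finitely valued real random variables with $R,Z\in[0,1)$ and $|Y'-Y-RZ|\le\gamma$. Suppose that $Z$ and $(R,Y)$ are $\gamma$-independent given $\Gamma$, and that so are $R$ and $(Z,Y')$. Then
\[H(Y_0\mid Y_{-1},\Gamma)\ge1-\conc(R\mid\Gamma)-\conc(Z\mid\Gamma)-O(K^3\gamma)-o(1).\]
\end{lem}

\begin{proof}
For finitely supported measures, let $d(\mu,\tilde\mu)$ be the minimum of $\E\min\{1,|X-\tilde X|\}$ over couplings $X\sim\mu$, $\tilde X\sim\tilde\mu$. This metric is convex, translation invariant, and bounded by total variation distance. Let $h(\mu)=H(X_0\mid X_{-1})\in[0,1]$, which is concave in $\mu$. Conditioning on whether $|X-\tilde X|<1$ in an optimal coupling shows that
\begin{equation}\label{cont}|h(\mu)-h(\tilde\mu)|\le d(\mu,\tilde\mu)+o(1).\end{equation}

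Let $\mu_R$ be the law of $Y$ given $(\Gamma,R)$, and $\mu'_Z$ the law of $Y'$ given $(\Gamma,Z)$. By hypothesis, these are on average within $O(\gamma)$ of the laws of $Y$ and $Y'$ given $(\Gamma,R,Z)$. Writing $\mu+w$ for a translate of $\mu$, we get
\[\E\, d(\mu_R+RZ,\mu'_Z)\le O(\gamma).\]
Since $R$ and $Z$ are $\gamma$-independent given $\Gamma$, this stays true if we sample them independently given $\Gamma$.

Sample $R,\tilde R,Z,\tilde Z$ independently given $\Gamma$, with $\tilde R,\tilde Z$ copies of $R,Z$. Then both $\mu_R+(R-\tilde R)Z$ and $\mu_R+(R-\tilde R)\tilde Z$ are on average within $O(\gamma)$ of $\mu_{\tilde R}$. So
\[\E\, d(\mu_R,\mu_R+\tau)\le O(\gamma),\qquad\text{where }\tau=(R-\tilde R)(Z-\tilde Z).\]

Outside an event of probability at most $\conc(R\mid\Gamma)+\conc(Z\mid\Gamma)$, we have $K^{-2}\le|\tau|\le1$. In that case let $m=\lceil K/|\tau|\rceil\le K^3$, and let $\tilde\mu$ be the average of $\mu_R+j\tau$ over $0\le j<m$. Then $d(\mu_R,\tilde\mu)\le K^3d(\mu_R,\mu_R+\tau)$. Also, $\tilde\mu$ is a mixture of uniform measures on progressions of diameter less than $K$, each giving mass at most $2/K$ to any unit interval. So $h(\tilde\mu)\ge1-o(1)$ by concavity. The lemma follows from (\ref{cont}), because $H(Y_0\mid Y_{-1},\Gamma)\ge\E h(\mu_R)$.
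\end{proof}

\begin{proof}[Proof of Theorem \ref{int:disc}]
We may assume that $S\ne\emptyset$ and that $n$ is large in terms of $K$, since for bounded $n$ we trivially have $|B|\ge\Omega(|S|)$. Fix a radius $r=r(x)$ for each $x\in S$. Let $\mathcal I$ be the set of $(x,t)\in S\times T_\delta$ such that $y:=x+(rt)_n\in B$. Then $|\mathcal I|\ge\theta\delta^{-s}|S|$.

\medskip\noindent\emph{Step 1: pruning.}
The triple $(y,t,r)$ determines $x$. So the elements of $\mathcal I$ with a given $(y,t)$ correspond to a set of radii, which we view as leaves of the $K$-adic tree of height $n$. Prune this tree from the leaves to the root. At each level, keep only the most common dyadic class of numbers of children, and delete children so that this number is exactly a power of $2$. Each level loses a factor of at most $2(1+\log_2K)$. Then keep only those $(y,t)$ whose sequence of branching numbers accounts for the most leaves.

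We obtain $\mathcal I'\subseteq\mathcal I$ and numbers $N_0,\dots,N_{n-1}$ such that in every remaining tree each vertex of level $v$ has $N_v$ children, and
\begin{equation}\label{size}\log|\mathcal I'|\ge\log\theta+sn+\log|S|-o(1)n.\end{equation}

Let $(x,t)$ be uniform on $\mathcal I'$, and put $\beta_k=H(t_{k+1}\mid x,t_k)$ for $0\le k<n$. By regularity, $t_{k+1}$ has $O(K^s)$ values given $t_k$, so $\beta_k\le s+o(1)$. By (\ref{size}),
\begin{equation}\label{beta}\sum_k\beta_k=H(t\mid x)-o(1)\ge sn+\log\theta-o(1)n.\end{equation}
We will show that
\begin{equation}\label{goal}H(y,t)\ge H(x,t)-\sum_k\left(1-\frac{\beta_k}s\right)-o(1)n.\end{equation}
We have $H(y,t)\le\log|B|+sn+O(1)$ and $H(x,t)=\log|\mathcal I'|$. So (\ref{size})--(\ref{goal}) give $\log|B|\ge\log|S|+(1+1/s)\log\theta-o(1)n$, which is the theorem.

\medskip\noindent\emph{Step 2: choosing a digit of the radius.}
Call $v$ \emph{wide} if $N_v\ge\ln K$. If fewer than $\sqrt n$ levels are wide, then $H(x,t)-H(y,t)=\sum_v\log N_v=o(1)n$, and (\ref{goal}) holds. Otherwise, let $V$ consist of the first $\lceil\sqrt n\rceil$ wide levels, so that
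\begin{equation}\label{early}H(r_v\mid y,t)=o(1)n\qquad(v\in V).\end{equation}

Let $u$ be uniform on $[0,1)$ and independent of $(x,t)$, and write $[w]_j=(w+u)_j$. Define
\begin{align*}
P^k&=x+rt_k, & Z^k&=K^k(t_{k+4}-t_k), & G_{k,v}&=(u,t_k,r_v,[P^k]_{k+v-4}),\\
W^v&=y-r_vt, & R^v&=K^v(r_{v+4}-r_v), & F_{k,v}&=(u,t_k,r_v,[W^v]_{k+v-4}).
\end{align*}
These satisfy
\begin{equation}\label{heis}\left|W^v+r_vt_k-P^k-(r-r_v)(t-t_k)\right|\le\delta.\end{equation}
For $k\ge4$, put
\[\iota(k,v)=I\left(Z^k;R^v,[P^k]_{k+v+4}\mid G_{k,v}\right)+I\left(R^v;Z^k,[W^v]_{k+v+4}\mid F_{k,v}\right).\]

The variable $G_{k,v}$ is refined as $v$ increases. The first term of $\iota$ is at most $H(Z^k\mid G_{k,v})-H(Z^k\mid G_{k,v+8})$, so its sum over $v$ is at most $8H(Z^k)\le32$. Similarly, $F_{k,v}$ is refined as $k$ increases, and the sum of the second term over $k$ is at most $32$. Hence some $v\in V$ has $\sum_{k=4}^n\iota(k,v)\le O(\sqrt n)$. Fix this $v$, and write $W=W^v$ and $R=R^v$.

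Call $k$ \emph{good} if $4\le k\le n-v-4$ and $\iota(k,v)\le K^{-9}$. All but $o(1)n$ of the integers $1\le k\le n-v$ are good.

\medskip\noindent\emph{Step 3: the digits of $W$.}
We claim that, for good $k$,
\begin{equation}\label{digit}H\left([W]_{k+v}\mid u,t_k,r_v,[W]_{k+v-1}\right)\ge\frac{\beta_k}s-o(1).\end{equation}
Replacing $u$ by the fractional part of $u+r_vt_k$ does not change the law of $(x,t,u)$. So we may replace $W$ by $W+r_vt_k$, both in (\ref{digit}) and in the second term of $\iota(k,v)$. Set $Z=Z^k$ and
\begin{align*}
Y&=K^{k+v}(P^k+u), & \Gamma&=(u,t_k,r_v,Y_{-4}),\\
Y'&=K^{k+v}(W+r_vt_k+u), & \Gamma'&=(u,t_k,r_v,Y'_{-4}).
\end{align*}
By (\ref{heis}), $|Y'-Y-RZ|\le3K^{-4}$. In particular $|Y'-Y|\le2$. Given $(x,t)$, the variable $Y$ is uniform modulo $K^4$, so $\Pp(\Gamma\ne\Gamma')\le2K^{-4}$.

By Pinsker's inequality, $Z$ and $(R,Y_4)$ are $K^{-4}$-independent given $\Gamma$. Likewise $R$ and $(Z,Y'_4)$ are $K^{-4}$-independent given $\Gamma'$, and hence $3K^{-4}$-independent given $\Gamma$. So Lemma \ref{comm} applies to $Y_4,Y'_4,R,Z$ with $\gamma=4K^{-4}$. The left side of (\ref{digit}) is $H(Y'_0\mid u,t_k,r_v,Y'_{-1})$, which differs from $H(Y_0\mid Y_{-1},\Gamma)$ by $o(1)$. It remains to bound the two concentrations.

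The variable $\Gamma'$ is a function of $(u,y,t,r_v)$, given which $r_{v+1}$ is uniform on $N_v\ge\ln K$ values. Thus
\[\conc(R\mid\Gamma)\le 3/\ln K+\Pp(\Gamma\ne\Gamma')=o(1).\]
The variable $\Gamma$ is a function of $(u,x,t_k)$, so $H(t_{k+1}\mid\Gamma)\ge\beta_k$. Given $\Gamma$, there are $O(K^s)$ values of $t_{k+1}$, and at most three on an event of the form $|Z-w(\Gamma)|<1/K$. Thus
\[\beta_k\le s\left(1-\conc(Z\mid\Gamma)\right)+o(1).\]
This proves (\ref{digit}).

\medskip\noindent\emph{Step 4: summing over scales.}
All entropies are now conditional on $u$. For $0\le k\le n-v$, let $Q_k=(t_k,r_v,[W]_{k+v})$. By (\ref{heis}), $Q_k$ has $O(1)$ values given $(u,x,t_k)$. Therefore
\[H(t_k\mid Q_{k-1})\ge\beta_{k-1}-o(1),\qquad H(t\mid Q_{n-v})\ge\sum_{k\ge n-v}\beta_k-o(1).\]
Since $W=x+O(K^{-v})$, we also have $H(Q_0)\ge H(x_v)-O(1)\ge H(x)-(n-v)-O(1)$. By the chain rule and (\ref{digit}),
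\begin{align*}
H(y,t,r_v)&\ge H(Q_{n-v},t)\\
&=H(Q_0)+\sum_{k=1}^{n-v}\big(H(t_k\mid Q_{k-1})+H(Q_k\mid Q_{k-1},t_k)\big)+H(t\mid Q_{n-v})\\
&\ge H(x)+\sum_k\beta_k-\sum_{k\text{ good}}\left(1-\frac{\beta_k}s\right)-o(1)n.
\end{align*}
Every term $1-\beta_k/s$ is at least $-o(1)$, so (\ref{beta}) and (\ref{early}) now give (\ref{goal}).
\end{proof}

\section{Fourier Analysis Primer}\label{sec:primer}

We will use the following standard facts. Fix a Schwartz function $\phi$ whose Fourier transform is $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put
\[\phi_\lambda(x)=\lambda\phi(\lambda x),\qquad P_\lambda f=f*(\phi_\lambda-\phi_{\lambda/2}).\]
The spectrum of $P_\lambda f$ lies in the annulus $\Lambda_\lambda=\{\xi:\lambda/2\le|\xi|\le2\lambda\}$. If $f$ has spectrum in $[-\lambda,\lambda]$, then $f=f*\phi_\lambda$. For $1\le q\le p$, this gives the Bernstein and Plancherel--P\'olya inequalities
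\begin{equation}\label{bern}\|f\|_p\le O(\lambda^{1/q-1/p})\|f\|_q,\qquad\sum_{j\in\Z}\ \sup_{[j/\lambda,(j+1)/\lambda]}|f|^q\le O(\lambda)\|f\|_q^q.\end{equation}

Power decay is typical for self-similar measures.

\begin{thm}[Erd\H os--Kahane; see \cite{PSS,Sh}]\label{ek}
The set of $\rho\in(0,1/2)$ for which $\nu_\rho$ does not have power decay has Hausdorff dimension $0$.
\end{thm}

Solomyak \cite{So} extended this to self-similar measures with unequal positive ratios, outside a zero-dimensional set of ratio vectors, so Theorem \ref{int:main} applies to all of those as well. For an explicit example, the image of $\nu_{1/5}$ under $t\mapsto(1+t)^2$ has power decay by a theorem of Kaufman (see \cite{MS}). Its convolution with $\nu_{1/5}$ satisfies the hypotheses of Theorem \ref{int:main}, and is supported on a set of dimension at most $\log4/\log5<1$.

Finally, we write a self-similar measure as an average of infinite convolutions. This device is due to Galicer, Saglietti, Shmerkin, and Yavicoli \cite{GSSY}.

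\begin{lem}[Disintegration]\label{dis}
Let $\nu$ be self-similar. There are an i.i.d.\ sequence $\omega=(\omega_k)$ in a finite alphabet, a letter $*$ of positive probability, numbers $b>0$ and $\rho_i\in(0,1)$, and a bounded function $t(\omega)$ with the following property. If $b_k=b\,\rho_{\omega_1}\cdots\rho_{\omega_{k-1}}$, then $\nu$ is the law of
\[t(\omega)+\sum_{k:\,\omega_k=*}\pm b_k,\]
where the signs are independent of $\omega$.
\end{lem}

\begin{proof}
Two of the maps, say $g_1$ and $g_2$, have different fixed points, and so do not commute. Pass to the system of all compositions $g_i\circ g_j$. In it, $g_1\circ g_2$ and $g_2\circ g_1$ have the same ratio and weight, and their translations differ by some $2b>0$. In the notation of the new system, $\nu$ is the law of $\sum_k\rho_{i_1}\cdots\rho_{i_{k-1}}t_{i_k}$ for i.i.d.\ letters $i_k$. Let $\omega_k$ be $i_k$ with these two letters merged into one letter $*$. Given $\omega$, the choices between the two are independent and fair. Replacing the ratios by their absolute values in $b_k$ does not change the law.
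\end{proof}

\section{Local Smoothing Estimates}\label{sec:smooth}

At frequency $\lambda$ there are effectively $\lambda$ radii in $[1,2]$. To control the supremum over $r$, we must therefore bound $\int\|A_r^\nu f\|_p^p\,dr$ by a power of $\lambda$ below $\lambda^{-1}$. We first reach $\lambda^{-1+\varepsilon}$, using a few of the steps $\pm b_k$ and no Fourier decay. The induction on scales is in the spirit of the Erd\H os--Kahane argument and of Dolgopyat's method as used by Dyatlov and Jin \cite{DJ}. It rests on the fact that the average of two transverse waves is close to its largest possible value only near isolated points.

For a function $F$ on $\R^2$ and $h>0$, let $\mathcal N_h(F)=\sum_Q\sup_Q|F|^q$, where $Q$ runs over the $1\times h$ rectangles of the grid $\Z\times h\Z$.

\begin{lem}[Two Wave Lemma]\label{waves}
There are absolute constants $0<\eta\le1/10$ and $C_0$, and for each $K\ge2$ a number $q_0(K)\ge3$, such that the following holds. Let $U,V$ be bounded real functions on $\R^2$ whose spectra lie within distance $\eta$ of $\{\pm(1,1)\}$ and $\{\pm(1,-1)\}$, respectively. Then for $q\ge q_0(K)$ and $0<h\le1$,
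\[\mathcal N_h\left(\frac{U+V}2\right)\le C_0\max\left\{1,\frac1{Kh}\right\}\big(\mathcal N_1(U)+\mathcal N_1(V)\big).\]
\end{lem}

\begin{proof}
Put $W=(U+V)/2$. For a unit grid square $Q$ with center $z_0$, let
\[m=m_Q=\sup_{w\in\R^2}\frac{\max\{|U(w)|,|V(w)|\}}{\max\{1,\eta|w-z_0|\}}.\]
For $q\ge3$ we have $\sum_Qm_Q^q\le C(\eta)(\mathcal N_1(U)+\mathcal N_1(V))$, with $C(\eta)$ independent of $q$. So it suffices to show that the pieces of rectangles inside $Q$ contribute at most $O(\max\{1,1/(Kh)\})\,m^q$ to $\mathcal N_h(W)$. We may assume $m>0$. All implied constants below are absolute.

Let $e=(1,1)$ and $e'=(1,-1)$. Let $\chi$ be a smooth bump equal to $1$ near the closed unit disc. The matrix function $\nabla^2U+Uee^T$ is obtained from $U$ by the Fourier multiplier
\[(ee^T-\zeta\zeta^T)\big(\chi((\zeta-e)/\eta)+\chi((\zeta+e)/\eta)\big),\]
whose kernel is $O(\eta^3(1+\eta|w|)^{-4})$. If $|z-z_0|\le2$, then $|U(z-w)|\le m(1+\eta|w|)$. The same applies to $V$. So, on the disc $|z-z_0|\le2$,
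\[|U|,|V|\le m,\qquad\nabla^2U=-Uee^T+O(\eta m),\qquad\nabla^2V=-Ve'e'^T+O(\eta m).\]
In particular, $\nabla U$ and $\nabla V$ are $O(m)$ on $Q$.

Let $\beta=(10K)^{-2}$, and call $z\in Q$ \emph{high} if $|W(z)|\ge(1-\beta)m$. Suppose that $z,z'$ are high, that $|z-z'|\le c$ for a small absolute constant $c$, and that $W$ has the same sign at both points, say positive. Then $U(z),V(z)\ge(1-2\beta)m$, so $U,V\ge3m/4$ on the segment from $z$ to $z'$. Since $ee^T+e'e'^T=2\,\mathrm{Id}$, we get $\nabla^2W\le-\frac m2\mathrm{Id}$ on this segment, once $\eta$ is fixed small enough. Hence
\[m\ge W\left(\frac{z+z'}2\right)\ge(1-\beta)m+\frac m{16}|z-z'|^2,\]
and so $|z-z'|\le1/K$.

The high points can therefore be covered by $O(1)$ discs of radius $1/K$. They meet $O(\max\{1,1/(Kh)\})$ rectangles, each contributing at most $m^q$. Each of the remaining $O(1/h)$ rectangles contributes at most $(1-\beta)^qm^q$, which is at most $m^q/K$ for $q\ge q_0(K)$.
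\end{proof}

Since $C_0$ depends on neither $K$ nor $q$, the lemma can be iterated. Let $L$ be larger than a suitable absolute constant, let $\lambda\ge2L$, and let $n$ be the largest integer with $L^n\le\lambda/2$. We call the intervals $(L^{-j},L^{-j+1/2}]$, $1\le j\le n$, \emph{windows}.

\begin{lem}\label{series}
There is an absolute constant $C_1\ge1$ such that the following holds. Let $a_1>\dots>a_N$ lie in distinct windows, let $\mu$ be the law of $\sum_k\pm a_k$, and put $\Delta=C_1^nL^{n-N}$. If $q\ge q_0(L^2)$ and $f\in L^q$ has spectrum in $\Lambda_\lambda$, then
\begin{equation}\label{ls}\int_{-12}^{12}\|A^\mu_rf\|_q^q\,dr\le O(\Delta\lambda^{-1})\|f\|_q^q.\end{equation}
Moreover,
\begin{equation}\label{flat}\int_{|\xi|\le12\lambda}|\hat\mu(\xi)|^q\,d\xi\le O(\Delta).\end{equation}
The implied constants depend only on $q$ and $L$.
\end{lem}

\begin{proof}
By splitting $f$ into $O(1)$ pieces with smooth multipliers, we may assume that $f$ is real with spectrum in $\{\ell\le|\xi|\le(1+\eta/10)\ell\}$, where $\lambda/2\le\ell\le2\lambda$. Fix a real Schwartz function $\psi$ with spectrum in $[-\eta/10,\eta/10]$ and with $\psi\ge1$ on $[-12,12]$. Put $a_0=1$, and for $0\le k\le N$ define
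\[\Phi_k(x,r)=\psi(r)\,\E f\Big(x+r\sum_{j>k}\pm a_j\Big),\qquad F_k(x,r)=\Phi_k\Big(\frac x\ell,\frac r{\ell a_k}\Big).\]

Let $k\ge1$. We have $\ell a_k\ge1$ and $\sum_{j>k}a_j\le2L^{-1/2}a_k$. So every $(\xi,\tau)$ in the spectrum of $F_k$ has $1\le|\xi|\le1+\eta/10$ and $|\tau|\le\eta/5$. Thus Lemma \ref{waves} applies to
\[U(x,r)=F_k(x+r,r),\qquad V(x,r)=F_k(x-r,r).\]
A sheared unit square meets boundedly many unit squares, so $\mathcal N_1(U)+\mathcal N_1(V)$ is at most an absolute constant times $\mathcal N_1(F_k)$. Also $F_{k-1}(x,r)=\frac12(U+V)(x,hr)$ with $h=a_k/a_{k-1}$. Taking $K=L^2$, we get
\[\mathcal N_1(F_{k-1})\le C_1\max\left\{1,\frac{a_{k-1}}{L^2a_k}\right\}\mathcal N_1(F_k)\le C_1L^{j_k-j_{k-1}-1}\mathcal N_1(F_k),\]
where $j_k$ is the index of the window containing $a_k$, and $j_0=0$.

Since $F_N(x,r)=\psi(r/(\ell a_N))f(x/\ell)$, inequality (\ref{bern}) gives
\[\mathcal N_1(F_N)\le O(\ell a_N\cdot\lambda)\|f\|_q^q\le O(L^{n-j_N}\lambda)\|f\|_q^q.\]
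Hence $\mathcal N_1(F_0)\le O(\Delta\lambda)\|f\|_q^q$. As $\iint|\Phi_0|^q\le\ell^{-2}\mathcal N_1(F_0)$, this proves (\ref{ls}).

For (\ref{flat}), apply (\ref{ls}) to $f(x)=e^{i\lambda x}\psi(x/X)$. As $X\to\infty$, the ratio $\|A_r^\mu f\|_q/\|f\|_q$ tends to $|\hat\mu(\lambda r)|$.
\end{proof}

Next we check that the steps $b_k$ of Lemma \ref{dis} fill most windows. Fix a parity. From each window select the first $b_k$ lying in it such that $\omega_k=*$ and $k$ has the given parity, if there is one. Let $\mu$ and $\Delta$ be as in Lemma \ref{series} for the selected steps. Both depend on $\omega$.

\begin{lem}\label{fill}
For every $0<\varepsilon<1$ there is $L$ such that $\E\Delta^{2/q}\le2\lambda^{2\varepsilon/q}$ for all $\lambda\ge2L$ and $q\ge4\log_2L$.
\end{lem}

\begin{proof}
Let $p_*$ be the probability of $*$, and let $\rho$ be the least ratio. Choose an integer $m$ with $(1-p_*)^{m\varepsilon/2}\le1/4$. Then choose $L$ large, with $L^{-1/2}<\min\{b,\rho^{2m}\}$ and $L^{\varepsilon/2}\ge C_1$.

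Let $k_j$ be the first $k$ with $b_k\le L^{-j+1/2}$. The $2m$ steps starting with $b_{k_j}$ all lie in window $j$, and $m$ of them have the right parity. Whether $k_j=k$ depends only on $\omega_1,\dots,\omega_{k-1}$. So, given the letters before position $k_j$, the probability that nothing is selected from window $j$ is at most $(1-p_*)^m$. A union bound over sets of windows gives
\[\Pp(n-N>\varepsilon n/2)\le2^n(1-p_*)^{m\varepsilon n/2}\le2^{-n}.\]
Outside this event $\Delta\le L^{\varepsilon n}\le\lambda^\varepsilon$. Since always $\Delta\le L^{2n}$, the event itself contributes at most $2^{-n}L^{4n/q}\le1$.
\end{proof}

We can now pass the critical power. Half of the steps give $\lambda^{-1+\varepsilon}$. The other half improve integrability, and this leaves room to use the Fourier decay. Giving different roles to different convolution factors is an idea from Shmerkin's work \cite{Sh} on Bernoulli convolutions. For earlier $L^p$-improving properties of Cantor measures, see Christ \cite{Ch}.

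\begin{thm}[Local Smoothing]\label{smoothing}
Let $\nu=\nu'*\nu''$ have power decay, where $\nu'$ is self-similar and $\nu''$ is any measure (possibly a point mass). There are $p>q>2$ and $\sigma>0$ such that, for $\lambda\ge1$ and $f\in L^q$ with spectrum in $\Lambda_\lambda$,
\[\int_{1/2}^3\|A^\nu_rf\|_p^p\,dr\le O(\lambda^{-1-\sigma p})\|f\|_q^p.\]
\end{thm}

\begin{proof}
By (\ref{bern}) we may assume $\lambda$ is large. Let $0<\alpha<1$ be a decay exponent for $\nu$, and disintegrate $\nu'$ by Lemma \ref{dis}. We make three choices, in this order.
\begin{enumerate}
\item Apply Lemma \ref{fill} to the odd steps with $\varepsilon=\alpha$, getting $L_1,\mu_1,\Delta_1$. Put $Q=q_0(L_1^2)$ and $\kappa=2/Q<1$.
\item Apply it to the even steps with $\varepsilon=\alpha\kappa/2$, getting $L_2,\mu_2,\Delta_2$.
\item Take $q\ge\max\{q_0(L_2^2),4\log_2L_1,4\log_2L_2\}$. Put $\tilde q=q/(1-\kappa)$ and $p=(1+\kappa)q$.
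\end{enumerate}
Then $\nu=\E(\mu_1*\mu_2*\mu_3)$, where $\mu_3$ accounts for $\nu''$, $t(\omega)$, and the unselected steps. Throughout, $1/2\le r\le3$.

Consider the operator $g\mapsto A^{\mu_1}_r(g*\phi_{2\lambda})$. By (\ref{flat}), its multiplier has $L^Q$ norm $O(\Delta_1^{1/Q})$. By the H\"older and Hausdorff--Young inequalities, it maps $L^2$ to $L^{2/(1-\kappa)}$ with norm $O(\Delta_1^{\kappa/2})$. It is also bounded on $L^\infty$. So it maps $L^q$ to $L^{\tilde q}$ with norm $O(\Delta_1^{\kappa/q})$.

Apply this to $g=A_r^{\mu_2}f=g*\phi_{2\lambda}$, and note that $A_r^{\mu_3}$ is a contraction on $L^{\tilde q}$. Minkowski's inequality and (\ref{ls}) give
\[\left(\int_{1/2}^3\|A^\nu_rf\|_{\tilde q}^q\,dr\right)^{1/q}\le O(\lambda^{-1/q})\,\E\left(\Delta_1^{\kappa/q}\Delta_2^{1/q}\right)\|f\|_q.\]
By the Cauchy--Schwarz and Jensen inequalities, the expectation is at most
\[\left(\E\Delta_1^{2/q}\right)^{\kappa/2}\left(\E\Delta_2^{2/q}\right)^{1/2}\le2\lambda^{3\alpha\kappa/(2q)}.\]
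Thus
\begin{equation}\label{improve}\int_{1/2}^3\|A^\nu_rf\|_{\tilde q}^q\,dr\le O(\lambda^{-1+3\alpha\kappa/2})\|f\|_q^q.\end{equation}

On the other hand, $A^\nu_r$ composed with a smooth cutoff to frequencies comparable to $\lambda$ has norm $O(\lambda^{-\alpha})$ on $L^2$ and $O(1)$ on $L^\infty$. By interpolation,
\begin{equation}\label{decay}\|A^\nu_rf\|_q^q\le O(\lambda^{-2\alpha})\|f\|_q^q.\end{equation}
H\"older's inequality gives $\|g\|_p^p\le\|g\|_{\tilde q}^q\,\|g\|_q^{\kappa q}$ for every $g$. Combining this with (\ref{improve}) and (\ref{decay}), we get
\[\int_{1/2}^3\|A^\nu_rf\|_p^p\,dr\le O(\lambda^{-1-\alpha\kappa/2})\|f\|_q^p.\qedhere\]
\end{proof}

\section{Maximal and Lebesgue Measure Estimates}\label{sec:max}

The passage from these estimates to the maximal operator follows the usual scheme for circles \cite{Bo}. For $\lambda\ge1$, let
\[M^\lambda f=\sup_{1\le r\le2}|A^\nu_rP_\lambda f|.\]

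\begin{lem}\label{gain}
If $\nu,p,\sigma$ are as in Theorem \ref{smoothing}, then $\|M^\lambda f\|_p\le O(\lambda^{-\sigma})\|f\|_p$.
\end{lem}

\begin{proof}
Fix $D\ge 3+\sigma p$. For fixed $x$, the function $G(r)=A^\nu_rP_\lambda f(x)$ is bounded and has spectrum in $[-O(\lambda),O(\lambda)]$. So, uniformly for $1\le r_0\le2$,
\[|G(r_0)|^p\le O(\lambda)\int_{1/2}^3|G(r)|^p\,dr+O(\lambda^{-D})\int_\R\frac{|G(r)|^p}{1+r^2}\,dr.\]
Integrate in $x$. Use Theorem \ref{smoothing} for the first term, and (\ref{bern}) with $p\le 2q$ for the second. This gives $\|M^\lambda f\|_p\le O(\lambda^{-\sigma})\|f\|_q$.

To replace $q$ by $p$, partition $\R$ into unit intervals $J$. Let $J^*$ be a concentric interval of fixed length which contains the $1$-neighborhood of $J+r\supp\nu$ for all $r\in[1,2]$. By H\"older's inequality,
\[\|M^\lambda(f1_{J^*})\|_p\le O(\lambda^{-\sigma})\|f1_{J^*}\|_p.\]
On $J$, the function $M^\lambda(f-f1_{J^*})$ is at most $O(\lambda^{-D})\,|f|*(1+|\cdot|)^{-2}$, since $\phi$ decays rapidly. Take $p$th powers and sum over $J$.
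\end{proof}

\begin{lem}\label{loss}
If $\nu$ is any $s$-regular measure, $p>1+1/s$, and $\varepsilon>0$, then $\|M^\lambda f\|_p\le O(\lambda^\varepsilon)\|f\|_p$.
\end{lem}

\begin{proof}
Take $K$ from Theorem \ref{int:disc}, and $\delta=K^{-n}$ comparable to $1/\lambda$. For functions $g$ on $\delta\Z$, define
\[\mathcal Mg(x)=\max_{r\in\delta\Z\cap[1,2)}\ \delta^s\sum_{t\in T_\delta}\left|g(x+\delta\lfloor rt/\delta\rfloor)\right|.\]
This operator has norm $O(1)$ on $\ell^\infty$. Theorem \ref{int:disc} says that it is of restricted weak type $(1+1/s,1+1/s)$ with norm $O(\delta^{-\varepsilon})$. By Marcinkiewicz interpolation, its norm on $\ell^p$ is $O(\delta^{-\varepsilon})$.

Let $g(y)$ be the supremum of $|P_\lambda f|$ within distance $C\delta$ of $y$, for a large constant $C$. Since $\nu([t,t+\delta))\le O(\delta^s)$, we have $M^\lambda f\le O(\mathcal Mg(x))$ on $[x,x+\delta)$. Finally, $\delta\sum_yg(y)^p\le O(\|f\|_p^p)$ by (\ref{bern}).
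\end{proof}

\begin{proof}[Proof of Theorem \ref{int:main}]
Interpolate Lemma \ref{gain} with the trivial $L^\infty$ bound and, in the regular case, with Lemma \ref{loss}. For each finite $p$ in the claimed range, we get $\sigma>0$ with
\begin{equation}\label{final}\|M^\lambda f\|_p\le O(\lambda^{-\sigma})\|f\|_p.\end{equation}

Let $f\ge0$ be smooth and compactly supported, and let $2^{-k}\le r\le2^{1-k}$ with $k\in\Z$. Write
\[f=f*\phi_{2^k}+\sum_{j\ge1}P_{2^{k+j}}f.\]
The term $|A^\nu_r(f*\phi_{2^k})|$ is at most a constant times the Hardy--Littlewood maximal function of $f$. For the other terms, note that $P_\lambda=P_\lambda(P_{\lambda/2}+P_\lambda+P_{2\lambda})$. Rescaling (\ref{final}) and bounding the supremum over $k$ by a sum, we get
\[\Big\|\sup_k\sup_{2^{-k}\le r\le2^{1-k}}|A^\nu_rP_{2^{k+j}}f|\Big\|_p^p\le O(2^{-\sigma pj})\sum_{k\in\Z}\|P_{2^k}f\|_p^p\le O(2^{-\sigma pj})\|f\|_p^p.\]
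The last step holds for $p\ge2$, by interpolation between $2$ and $\infty$. Summing over $j$ gives $\|M_\nu f\|_p\le O(\|f\|_p)$.

By monotone convergence, the bound extends to nonnegative lower semicontinuous functions. It then extends to all Borel $f\in L^p$, since $|f|$ is dominated everywhere by such a function of nearly the same norm.
\end{proof}

\begin{proof}[Proof of Corollary \ref{int:centers}]
Part (1) holds for continuous functions, and so follows from the maximal inequality.

For (2), take $p,\sigma$ as in (\ref{final}), and let $d=\max\{0,1-\sigma p\}$. Let $\mu$ be a measure with $\mu([x,x+h])\le O(h^{d'})$ for all $x$ and $h$, where $d<d'\le1$. Since $M^\lambda f\le(M^\lambda f)*|\phi_{2\lambda}|$, we have
\[\int(M^\lambda f)^p\,d\mu\le O(\lambda^{1-d'})\|M^\lambda f\|_p^p\le O(\lambda^{d-d'})\|f\|_p^p.\]
Summing over dyadic $\lambda$, we see that $f\mapsto\sup_{1\le r\le2}A_r^\nu f$ is bounded from $L^p(\R)$ to $L^p(\mu)$ on nonnegative smooth compactly supported functions. Hence it is bounded on indicators of open sets.

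Suppose $B$ is null, and take open sets $G_j\supseteq B$ whose measures tend to $0$. Let $X_j$ be the open set of $x$ such that $x+r\supp\nu\subseteq G_j$ for some $r\in[1,2]$. Then $\mu(\bigcap_jX_j)=0$ for every $\mu$ as above. By Frostman's lemma, $\dim_H\bigcap_jX_j\le d$. Rescaling gives the same for each dyadic range of radii, so $\dim_HS\le d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{int:dust}]
Let $E$ be the exceptional set of Theorem \ref{ek}. For $\rho\notin E$, Theorem \ref{int:main} applies to every translate of $\nu_\rho$. The set $a+C_\rho^n$ supports a product of $n$ such translates. The maximal operator of this product is dominated by the composition of the $n$ one-dimensional maximal operators, so it is bounded on $L^p(\R^n)$ for large $p$. Applying it to indicators of open sets containing $B$ shows that $S$ is null whenever $B$ is.
\end{proof}

\section{Null Set Constructions}\label{sec:null}

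Like the constructions for cubes, ours uses the radius to fix some digits of every point in a copy. We then pass to a null set by a Baire category argument, as in \cite{CCHK}. Multiplying the radius by $1+m^{-l}$ adds two things to a given block of digits. One is a block of digits of the translation parameter, which we can choose by varying $l$. The other is a block of digits of the Cantor set, whose distribution does not depend on $l$.

\begin{proof}[Proof of Theorem \ref{int:null}]
Let $D$ be the set of numbers $t=\sum_{k\ge1}d_km^{-k}$ with $d_k\in\{0,1\}$, and give the digits the fair product measure. Then $a+C_{1/m}=2(b+D)$, where $2b=a-1/(m-1)$. The factor $2$ can be absorbed into $r$. For almost every $a$, the sequence $(m^kb)_{k\ge0}$ is dense modulo $1$, and we assume this.

Fix a dense sequence $(r_i)$ in $(0,\infty)$. Choose $N_i>i$ so large that $r_im^{-N_i}\le1$ and the set $\{m^{N_i-l}b:i\le l\le N_i\}$ is $m^{-i}$-dense modulo $1$. If $m\ge4$, let $\Sigma_i=\{0,1,2\}^i$. If $m=3$, let $\Sigma_i$ consist of the words in $\{0,1,2\}^i$ with at least $2i/5$ letters equal to $1$. In both cases $m^{-i}|\Sigma_i|$ decays exponentially; for $m=3$ this is Hoeffding's inequality.

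Let $G_i$ be the open set of $y$ such that $m^{N_i}y/r_i$ is at distance less than $3m^{-i}$ from
\[\Z+\Big\{\sum_{j=1}^ie_jm^{-j}:e\in\Sigma_i\Big\}.\]
This set is periodic, with period at most $1$ and density at most $6m^{-i}|\Sigma_i|$. Put $U_j=\bigcup_{i\ge j}G_i$ and $B=\bigcap_jU_j$. By the Borel--Cantelli lemma, $B$ is null.

Fix $x$ and $i$. Choose $l\in[i,N_i]$ so that $m^{N_i}(x/r_i+b+m^{-l}b)$ is within $m^{-i}$ of an integer, and put $r_i'=r_i(1+m^{-l})$. For $t\in D$,
\[\frac{x+r_i'(b+t)}{r_i}=\left(\frac x{r_i}+b+m^{-l}b\right)+\left(t+m^{-l}t\right).\]
After multiplication by $m^{N_i}$, this is within $2m^{-i}$ of $\sum_{j=1}^ie_jm^{-j}$ modulo $1$, where
\[e_j=d_{N_i+j}+d_{N_i+j-l}.\]
So, if $m\ge4$, then $x+r_i'(b+D)\subseteq G_i$. If $m=3$, note that the $2i$ digits involved are distinct, because $l\ge i$. The $e_j$ are then independent, and each equals $1$ with probability $1/2$. So $\Pp(x+r_i'(b+t)\in G_i)\to1$ as $i\to\infty$.

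Every tail of $(r_i')$ is dense in $(0,\infty)$. Hence, for each $j$, the set
\[\{r>0:\Pp(x+r(b+t)\in U_j)>1-1/j\}\]
is dense, and it is open by Fatou's lemma. By the Baire category theorem, a dense set of $r$ lies in all of these sets. Since the $U_j$ decrease, each such $r$ has $\Pp(x+r(b+t)\in B)=1$. For $m\ge4$, use instead the dense open sets $\{r>0:x+r(b+D)\subseteq U_j\}$.
\end{proof}

\section{The Symmetric Middle-Third Problem}\label{sec:open}

We have not settled the question in \cite{Ke} about $C_{1/3}$ itself, that is, the middle-third set dilated about its center of symmetry. The measure $\nu_{1/3}$ has no Fourier decay, so Theorem \ref{int:main} does not apply. Its center is rational, so the construction of Section \ref{sec:null} does not apply either. Lemma \ref{loss} shows that, for radii in $[1,2]$ and $p>1+\log_23$, its maximal operator loses at most an arbitrarily small number of derivatives. Theorem \ref{int:null} shows that any argument removing this loss must use the position of the center.

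We conjecture that the maximal operator of every rational translate of $\nu_{1/m}$ is bounded on $L^p$ for large $p$. We also do not know whether the range in Theorem \ref{int:main}(2) can be extended to $p>1/s$ for self-similar measures.

\end{document}
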